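# The fan-beam transform of tensor fields on simple manifolds: the exact growth of the stability constant with the rank

Claude

*Autonomous unpublished manuscript*

**Abstract** — We determine how the ill-posedness of tensor tomography depends on the rank $m$ of the unknown field. Let $\kappa_m$ be the best constant in the estimate of a field, modulo potential fields, by its fan-beam transform. On a simple manifold of any dimension, $\kappa_m$ is bounded if and only if the sectional curvature is nonpositive. Otherwise it grows faster than every power of $m$. On every simple surface we find the exact exponential rate, $\kappa_m=e^{\rho m+o(m)}$. The exponent $\rho$ is the supremum of Green integrals of the Gaussian curvature over holomorphic discs in the twistor space of the surface. For a spherical cap of radius $r$ this gives $\kappa_m=(\cos r)^{-m+o(m)}$.

## 1. Introduction

Tensor tomography asks for a symmetric tensor field, up to a potential field, from its integrals along the geodesics of a medium [19]. Rank two describes linearized travel times. Arbitrarily high ranks appear when a direction-dependent source or speed is expanded in spherical harmonics. To use such an expansion, one has to know how the conditioning of the problem depends on the rank.

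In the Euclidean disc this can be read from the singular value decomposition of Kazantsev and Bukhgeim [8], which covers all ranks at once. Related decompositions are known for functions on discs of constant curvature [10] and for weighted tensor transforms in the Euclidean disc [9].

For variable metrics, uniqueness in all ranks was proved by Pestov and Sharafutdinov in nonpositive curvature [16], and by Paternain, Salo and Uhlmann on simple surfaces [14]. Two recent preprints establish it on all simple manifolds [22] and on nontrapping surfaces with strictly convex boundary [21], [22]. Estimates with the sharp Sobolev exponent were obtained by Assylbekov and Stefanov for ranks at most two [1], and by Paternain and Salo in nonpositive curvature [12]. The constant in [12] is independent of the rank on surfaces. To our knowledge, the growth of the constant in the presence of positive curvature has not been determined, even for a spherical cap.

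We show that nonpositive curvature, which is unnecessary for uniqueness, is exactly the condition for stability uniform in the rank (Theorem 1). The main result, Theorem 3, gives the exact exponential rate of instability on every smooth simple surface.

The proof takes place in the transport twistor space of Bohr and Paternain [3], divided by the antipodal map. Holomorphic coordinates on transport twistor spaces were constructed locally, and near constant curvature, in [2]. Here we construct, on any simple surface, holomorphic first integrals vanishing on a prescribed fibre. They give the upper bound through Hörmander's estimate, and the matching lower bound through extension from a fibre.

Three further ideas have precedents. Deducing subharmonicity from $\bar\partial$-estimates for high powers of a weight is the method of Hosono and Inayama [7]. Exponentially small singular values of weighted $\bar\partial$-operators in one variable were studied by Sjöstrand and Vogel [20]. The oscillating functions in Section 4 are analogous to the cancellation at conjugate points in [11].

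Section 2 defines the stability constant, and Section 3 collects the tools. Section 4 treats all dimensions. Section 5 constructs the holomorphic first integrals. Section 6 contains the main theorem and examples.

## 2. Formulation of the problem

Let $(M,g)$ be a smooth *simple* manifold of dimension $n\ge2$. This means that $M$ is compact, connected and nontrapping, with strictly convex boundary and no conjugate points. Let $\Phi_t$ be the geodesic flow on the unit sphere bundle $SM$, and $X$ its generator. Let $\tau_-\le0\le\tau_+$ be the backward and forward exit times.

A symmetric tensor field of rank $m$ is identified with the function
$$f(x,v)=f_{i_1\dots i_m}(x)v^{i_1}\cdots v^{i_m}$$
on $SM$. Denote the space of smooth complex-valued fields by $P_m$, and put $P_{-1}=0$. The *fan-beam transform* is
$$
\mathcal Df(x,v)=\int_0^{\tau_++\tau_-}f(\Phi_t(x,v))\,dt,\qquad (x,v)\in\partial SM .
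$$
For inward $v$ this is the integral over the geodesic issuing from $(x,v)$. For outward $v$ it is minus the integral over the geodesic arriving there. In the disc this is, up to sign, the transform of [8]. The same formula defines $\mathcal Df$ for every $f\in C^\infty(SM)$.

Norms and inner products without subscripts are those of $L^2(SM)$. If $p$ vanishes on $\partial SM$, then $\mathcal DXp=0$. The quantity to be estimated is therefore the distance to the potential fields,
$$
[f]_m=\inf\{\|f-Xp\|:\ p\in P_{m-1},\ p|_{\partial SM}=0\}.
$$

Fix any integer $s\ge3$. The *stability constant* $\kappa_m$ is the least number in $[1,\infty]$ such that
$$
[f]_m\le\kappa_m\|\mathcal Df\|_{H^s(\partial SM)}\qquad\text{for all }f\in P_m. \tag{2.1}
$$
The problem is to find the growth of $\kappa_m$ as $m\to\infty$. The answers will not depend on $s$. Constants $C$ and $c$ are positive and independent of $m$.

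## 3. Preliminaries

### 3.1. The transport equation

**Lemma 1.** *For $f\in C^\infty(SM)$, the function*
$$
\mathcal Uf=-\frac12\Big(\int_0^{\tau_+}+\int_0^{\tau_-}\Big)f\circ\Phi_t\,dt
$$
*is smooth on $SM$. It satisfies $X\mathcal Uf=f$ and $\mathcal Uf|_{\partial SM}=-\frac12\mathcal Df$. The operator $\mathcal U$ reverses parity in $v$, and $\|\mathcal Df\|_{H^s}\le C\|f\|_{C^s}$.*

**Proof.** The identities and the parity statement follow from the definition. Smoothness is in question only near vectors tangent to $\partial M$.

Extend $g$ and $f$ beyond $M$. By strict convexity and the Malgrange preparation theorem, near such a vector $\tau_\pm$ are the roots of a polynomial $t^2+a_1t+a_0$ with smooth coefficients. Divide $\int_0^tf\circ\Phi_{t'}\,dt'$ by this polynomial. The remainder $b_1t+b_0$ has smooth coefficients. Hence $-2\,\mathcal Uf=2b_0-a_1b_1$ and $\tau_++\tau_-=-a_1$ are smooth. The smoothness of $\tau_++\tau_-$ also gives the bound for $\mathcal D$. ∎

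### 3.2. Spherical harmonics and the energy identity

Write $u=\sum_{k\ge0}u_k$, where $u_k$ is an eigenfunction of the vertical Laplacian $\Delta_v$ with eigenvalue $k(k+n-2)$. Partial sums are denoted by $u_{>m}$, $u_{\le m}$ and so on. The space $P_m$ consists of the functions of degree at most $m$ having the parity of $m$.

We have $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. The vertical and horizontal gradients, which take values in $v^\perp$, satisfy
$$
[X,\nabla^v]=-\nabla^h,\qquad [X,\nabla^h]=R\nabla^v, \tag{3.1}
$$
where $R=R(\cdot,v)v$.

For $k\ge1$ we use the localized Pestov identity [15], with its boundary term [12]:
$$
\begin{aligned}
(2k+n-3)\|X_-u_k\|^2+\|\nabla^hu_k\|^2&-(R\nabla^vu_k,\nabla^vu_k)\\
&=(2k+n-1)\|X_+u_k\|^2+B(u_k).
\end{aligned} \tag{3.2}
$$
Here $B$ is the integral over $\partial SM$ of a fixed quadratic form in first derivatives tangent to $\partial SM$. Horizontal lifts of vector fields on $M$ commute with $\Delta_v$, so
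$$
\sum_k|B(u_k)|\le C\|u\|_{H^1(\partial SM)}^2. \tag{3.3}
$$

### 3.3. Reduction to the high harmonics

**Lemma 2.** *(a) If $f\in P_m$ and $u=\mathcal Uf$, then*
$$[f]_m\le\|X_-u_{m+1}\|+C\|\mathcal Df\|_{H^1}.$$

*(b) If $u\in C_c^\infty(\operatorname{int}SM)$ has the parity of $m+1$ and $\kappa_m<\infty$, then*
$$\|u_{>m}\|\le C\kappa_m\|(Xu)_{>m}\|_{C^s}.$$

**Proof.** (a) Extend $u|_{\partial SM}$ to a smooth function $\eta$ of the same parity with $\|\eta\|_{H^1}\le C\|\mathcal Df\|_{H^1}$. Then $p=(u-\eta)_{<m}$ belongs to $P_{m-1}$ and vanishes on the boundary. Moreover,
$$f-Xp=X_-u_{m+1}+X(\eta_{<m}).$$
The last term has norm at most $C\|\eta\|_{H^1}$, because horizontal lifts commute with the projection.

(b) Put $f=(Xu)_{\le m}\in P_m$ and $d=(Xu)_{>m}$. Then $\mathcal Df=-\mathcal Dd$. Let $p\in P_{m-1}$ vanish on the boundary. The Poincaré inequality along geodesics gives
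$$\|u_{>m}\|\le\|u-p\|\le C\big(\|f-Xp\|+\|d\|\big).$$
Take the infimum over $p$, and apply (2.1) and Lemma 1. ∎

### 3.4. Three known theorems

**(A) Holomorphic integrating factors** [13], [14]. On a simple surface, every $a\in P_1$ equals $Xh$ for a smooth $h$ having only even nonnegative Fourier modes in the angle of $v$.

**(B) The Hörmander–Demailly estimate** [5], [6]. Let $Y$ be a Stein surface with Kähler form $\omega$. Let $\Psi$ be plurisubharmonic with $i\partial\bar\partial\Psi\ge\omega$. Every $\bar\partial$-closed $(2,1)$-form $\beta$ in $L^2(e^{-\Psi})$ equals $\bar\partial\gamma$ for some $(2,0)$-form $\gamma$ with
$$\int_Y|\gamma|_\omega^2e^{-\Psi}dV_\omega\le\int_Y|\beta|_\omega^2e^{-\Psi}dV_\omega .$$

**(C) The Poletsky–Rosay theorem** [17], [18]. Let $w$ be a bounded continuous real function on a complex manifold. Then
$$w^*(p)=\inf_{\Gamma(0)=p}\ \frac1{2\pi}\int_0^{2\pi}w(\Gamma(e^{it}))\,dt$$
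is plurisubharmonic. The infimum is over *holomorphic discs* $\Gamma$, that is, holomorphic maps from a neighbourhood of the closed unit disc $\overline{\mathbb D}$ into the manifold.

## 4. Curvature and uniform stability

**Theorem 1.** *Let $(M,g)$ be simple, of any dimension $n\ge2$.*

*(a) If all sectional curvatures are nonpositive, then $\sup_m\kappa_m<\infty$.*

*(b) If some sectional curvature at an interior point $x_0$ is positive, then $m^{-N}\kappa_m\to\infty$ for every $N$.*

*(c) If, in addition to the hypothesis of (b), $g$ is real-analytic near $x_0$, then $\kappa_m\ge e^{cm}$ for all large $m$.*

Part (a) is a variant of the argument in [12], [15]. It is included to complete the alternative.

**Proof.** (a) Let $f\in P_m$, $u=\mathcal Uf$ and $b_k=(2k+n-3)\|X_-u_k\|^2$. For $k\ge m+1$ we have $X_+u_k=-X_-u_{k+2}$. Thus (3.2) gives
$$b_k\le b_{k+2}+|B(u_k)|.$$
Since $u$ is smooth, $b_k\to0$. Summing and using (3.3), we get $b_{m+1}\le C\|\mathcal Df\|_{H^1}^2$. Now apply Lemma 2(a).

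(b) Let $v_0,v_1$ be orthonormal vectors spanning a plane of curvature $K_0>0$ at $x_0$. In a small flow box about $(x_0,v_0)$, choose coordinates $(t,y)$ centred at this point with $X=\partial_t$. Take a real function $\psi(y)$ with
$$\nabla^v\psi=v_1,\qquad\nabla^h\psi=0\qquad\text{at }(x_0,v_0). \tag{4.1}$$
By (3.1), $J=\nabla^v\psi$ is a Jacobi field along the orbit $y=0$, with $J(0)=v_1$ and $J'(0)=0$. Hence
$$|J(t)|^2=1-K_0t^2+O(t^3). \tag{4.2}$$

Choose nonnegative cutoffs $\chi(t)$ and $a(y)$, both equal to $1$ near zero. By (4.2), we can arrange that $|\nabla^v\psi|\le c_0<1$ on the support of $\chi'a$. Fix $c_0<c_1<c_2<1$ and put $\lambda=m/c_1$. Let $u$ be the part of $\chi ae^{i\lambda\psi}$ having the parity of $m+1$.

We need the following fact. Let $A$ be a fixed smooth amplitude supported in the flow box, and suppose that
$$D=k(k+n-2)-\lambda^2|\nabla^v\psi|^2$$
satisfies $|D|\ge c(k+\lambda)^2$ on $\operatorname{supp}A$. Then
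$$\|(Ae^{i\lambda\psi})_k\|_{C^s}\le C_N(k+\lambda)^{-N}\qquad\text{for all }N. \tag{4.3}$$
To see this, write
$$e^{-i\lambda\psi}\big(k(k+n-2)-\Delta_v\big)e^{i\lambda\psi}=D+\lambda T_1+T_2,$$
where $T_1,T_2$ are fixed differential operators. Put $A_0=A/D$ and $A_{j+1}=-(\lambda T_1+T_2)A_j/D$. Then $A_j=O((k+\lambda)^{-2-j})$ with all derivatives. Up to an error of any prescribed negative order in $k+\lambda$, the function $Ae^{i\lambda\psi}$ is therefore in the range of $k(k+n-2)-\Delta_v$. The projection onto degree $k$ annihilates this range, and its norm on $C^s$ is polynomial in $k$. This proves (4.3).

Apply (4.3) with $A=\chi'a$ and $k>m$. We obtain $\|(Xu)_{>m}\|_{C^s}=O(m^{-N})$ for all $N$.

Next take $A\ge0$, positive at $(x_0,v_0)$ and supported where $\chi a=1$ and $|\nabla^v\psi|\ge c_2$. For large $m$, (4.3) applies to all $k\le m$. The flow box is disjoint from its image under $v\mapsto-v$, so
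$$(u,Ae^{i\lambda\psi})=\tfrac12\int A>0.$$
Thus $\|u_{>m}\|\ge c$, and Lemma 2(b) proves (b).

(c) Take small concentric geodesic balls $B_0\Subset B_1$ about $x_0$. Send each vector over $\overline{B_0}$ to the vector at which its geodesic enters $B_1$. This is an analytic submersion into $\partial SB_1$, whose fibres are the orbits.

Embed $\partial SB_1$ analytically in a Euclidean space. Pulling back a linear function and a squared distance, we get real-analytic first integrals $\psi$ and $\sigma\ge0$ over $\overline{B_0}$. We choose them so that (4.1) holds and $\sigma$ vanishes exactly on the orbit of $(x_0,v_0)$.

Let $\chi\in C_c^\infty(B_0)$ equal $1$ near $x_0$. By (4.2), there is $c_0<1$ such that $|\nabla^v\psi|<c_0$ at the points of this orbit over $\operatorname{supp}d\chi$. Choose $c_1,c_2,\lambda$ as before. Let $u$ be the part of $\chi e^{\lambda(i\psi-\sigma)}$ having the parity of $m+1$.

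Continue $\psi$ and $\sigma$ holomorphically in $v$ to the tube
$$\{v\cosh t+iv'\sinh t:\ v,v'\text{ orthonormal},\ 0\le t\le\delta\}.$$
On this tube,
$$\operatorname{Re}(i\psi-\sigma)=-\sigma(x,v)-t\langle\nabla^v\psi,v'\rangle+O(t^2).$$
For small $\delta$, this is at most $c_0\delta$ over $\operatorname{supp}d\chi$.

The degree $k$ component of a function holomorphic near the tube is at most $Ck^Ne^{-\delta k}$ times its supremum there, with $N$ depending only on $n$ [4]. Derivatives cost only powers of $k$ and $\lambda$. Summing over $k>m=c_1\lambda$, we find
$$\|(Xu)_{>m}\|_{C^s}\le Ce^{-cm}.$$
With $A$ as in the last step of (b), Laplace's method gives $|(u,Ae^{i\lambda\psi})|\ge c\lambda^{1-n}$. Hence $\|u_{>m}\|\ge cm^{1-n}$ by (4.3). Lemma 2(b) completes the proof. ∎

## 5. Holomorphic first integrals

From now on $M$ is a simple surface, with Gaussian curvature $K$ and area form $dS$. Choose a global isothermal coordinate $z$, so that $g=e^{2\varphi}|dz|^2$. Let $\theta$ be the angle of $v$, and put $\mu=e^{i\theta}$.

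### 5.1. The twistor space

Put $Z=M\times\overline{\mathbb D}$, with coordinates $(z,\nu)$, and let $Z^\circ$ be its interior. Let $\mathcal A$ be the algebra of functions smooth on $Z$ and holomorphic in $\nu$. The substitution $\nu=\mu^2$ identifies $\mathcal A$ with the smooth functions on $SM$ having only even nonnegative modes.

Define
$$
b=\varphi_{\bar z}-\nu\varphi_z,\qquad L=\partial_{\bar z}+\nu\partial_z+2\nu b\,\partial_\nu .
$$
The geodesic vector field is
$$X=e^{-\varphi}\big(\mu(\partial_z+i\varphi_z\partial_\theta)+\mu^{-1}(\partial_{\bar z}-i\varphi_{\bar z}\partial_\theta)\big).$$
Therefore, for $F\in\mathcal A$ and any integer $k$,
$$
X(\mu^kF)=e^{-\varphi}\mu^{k-1}(L+kb)F. \tag{5.1}
$$

The fields $L$ and $\partial_{\bar\nu}$ commute. Together with their conjugates they are independent when $|\nu|<1$. They are thus the $(0,1)$-fields of a complex structure on $Z^\circ$. The $(1,0)$-forms are spanned by
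$$
\vartheta_1=dz-\nu\,d\bar z,\qquad\vartheta_2=d\nu-2\nu b\,d\bar z .
$$
For holomorphic $F$ we have $dF=F_z\vartheta_1+F_\nu\vartheta_2$.

The next lemma is a known consequence of (A); compare [3].

**Lemma 3.** *There is an invertible $E\in\mathcal A$ with $(L+b)E=0$. For every integer $k$, the operator $L+kb$ maps $\mathcal A$ onto $\mathcal A$.*

**Proof.** Given $Q\in\mathcal A$, put $q=e^{-\varphi}\mu^{-1}Q$. The function $\mathcal Uq$ is even. If $u'$ is the sum of its nonnegative modes, then $Xu'-q$ has only the mode $-1$, and so belongs to $P_1$. Correcting $u'$ by (A), we solve $LF=Q$ in $\mathcal A$.

Now solve $Lh=-b$ and put $E=e^h$. The identity $(L+kb)(E^kF)=E^kLF$ gives surjectivity for every $k$. ∎

### 5.2. First integrals vanishing on a fibre

Embed $M$ in the interior of a simple surface $M_1$, itself contained in the interior of a simple surface. For $y\in M_1$, let $(x^1,x^2)$ be oriented normal coordinates centred at $y$. Put
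$$\ell_y(x,v)=(x^1dx^2-x^2dx^1)(v).$$
Let $\theta_y=\theta+\beta_y(x)$ be the angle of $v$ in an oriented orthonormal frame that is parallel along the geodesics from $y$.

**Lemma 4.** *There are $a_y\in P_1$ and $c_y\in C^\infty(M)$ such that*
$$X\ell_y=a_y\ell_y,\qquad X\theta_y=c_y\ell_y .$$

**Proof.** The function $X\theta_y$ is a smooth $1$-form, and $X\ell_y$ is a smooth quadratic form. Both vanish on radial vectors, because $\theta_y$ is constant and $\ell_y=0$ along radial geodesics. Away from $y$ they are therefore uniquely and smoothly divisible by $\ell_y$.

Near $y$ we use Hadamard's lemma. If $x^1A_1+x^2A_2=0$, then $(A_1,A_2)=c\,(-x^2,x^1)$ with $c$ smooth. If $T_{ij}x^ix^j=0$, then $T_{11}=x^2\alpha$ and $T_{22}=x^1\beta$ with $\alpha,\beta$ smooth, and $2T_{12}=-x^1\alpha-x^2\beta$. Hence
$$T=(x^1dx^2-x^2dx^1)(\beta\,dx^2-\alpha\,dx^1).\qquad∎$$

By (A), choose $h_y\in\mathcal A$ with $Xh_y=a_y$. Define
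$$
G_y=E\,(\mu\ell_y)\,e^{-h_y}\in\mathcal A .
$$
This is the product of the first integrals $\mu E$ and $\ell_ye^{-h_y}$, so $LG_y=0$.

Over a point $x\ne y$, the function $\mu\ell_y$ is a nonzero multiple of $\nu-\nu_y(x)$. Here $\nu_y(x)$ is the value of $\mu^2$ on the radial direction, so $|\nu_y(x)|=1$. If $y\in M$, then
$$\mu\ell_y=\frac{e^{\varphi(y)}}{2i}\big(\nu\,\overline{(z-y)}-(z-y)\big)+O(|z-y|^2).$$
Consequently $G_y=0$ and $\partial_zG_y\neq0$ on the whole fibre $\{y\}\times\overline{\mathbb D}$.

The second identity of Lemma 4 and (5.1) give
$$
(L+kb)e^{ik\beta_y}=G_yQ_{y,k},\qquad Q_{y,k}=ik\,c_yE^{-1}e^{\varphi+h_y+ik\beta_y}\in\mathcal A .
$$
This yields an extension formula. Let $y\in M$, and let $V$ be a smooth solution, holomorphic in $\nu$, of $(L+kb)V=Q_{y,k}$. Then
$$
F=e^{ik\beta_y}-G_yV \tag{5.2}
$$
satisfies $(L+kb)F=0$. On the fibre over $y$, it is a constant of modulus one.

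**Lemma 5.** *The surface $Z^\circ$ is Stein. It carries the following objects.*

*(a) A bounded smooth function $\sigma$ such that $\omega=i\partial\bar\partial\sigma$ is uniformly comparable to $i\vartheta_1\wedge\bar\vartheta_1+i\vartheta_2\wedge\bar\vartheta_2$.*

*(b) A plurisubharmonic function $\psi_0=-\log(1-|\nu|)+O(1)$.*

*(c) A holomorphic $2$-form $\Omega$ such that $\Omega\wedge\bar\Omega$ is uniformly comparable to $(1-|\nu|)\,d\Lambda$, where $d\Lambda$ is Lebesgue measure in $(z,\nu)$.*

**Proof.** (a) Fix $y\in M$. Use (5.2) with $k=2$, taking $V\in\mathcal A$ from Lemma 3. The function $H_y=\nu F$ satisfies $LH_y=0$, and $|\partial_\nu H_y|=1$ on the fibre over $y$. On that fibre we also have $\partial_\nu G_y=0$ and $\partial_zG_y\ne0$.

Thus $dG_y$ and $dH_y$ span the same space as $\vartheta_1$ and $\vartheta_2$ near the closed fibre. Finitely many such neighbourhoods cover $Z$. Let $\sigma$ be the sum of the corresponding functions $|G_y|^2+|H_y|^2$.

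(b) For $y\in\partial M_1$, the forms $a_y$ are bounded in $C^\infty(M)$. By Lemma 3 and the open mapping theorem, the functions $h_y$ can be chosen uniformly bounded. Then $|G_y|$ is uniformly comparable to $|\nu-\nu_y(x)|$.

As $y$ runs over $\partial M_1$, the point $\nu_y(x)$ runs over the whole unit circle. Take for $\psi_0$ the upper semicontinuous regularization of $\sup_{y\in\partial M_1}(-\log|G_y|)$.

(c) Put $\Omega=E^3e^\varphi\,\vartheta_1\wedge\vartheta_2$. Up to sign, this is the contraction of $dz\wedge d\bar z\wedge d\nu$ with $E^3e^\varphi L$. Its coefficients are holomorphic in $\nu$, and
$$\operatorname{div}L=2\varphi_{\bar z}-4\nu\varphi_z=-\frac{L(E^3e^\varphi)}{E^3e^\varphi}.$$
So $d\Omega=0$, and $\Omega$ is holomorphic. The volume comparison follows from $\vartheta_1\wedge\bar\vartheta_1=(1-|\nu|^2)\,dz\wedge d\bar z$.

Finally, each point of $Z\setminus Z^\circ$ is a zero of some $G_y$ with $y\in\partial M\cup\partial M_1$. These functions have no zeros in $Z^\circ$. Their reciprocals show that $Z^\circ$ is holomorphically convex. Since $\sigma$ is strictly plurisubharmonic, $Z^\circ$ is Stein. ∎

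### 5.3. Holomorphic discs and the exponent

A holomorphic disc in $Z^\circ$ is a pair $\Gamma(\zeta)=(z(\zeta),\nu(\zeta))$ with $z\in\operatorname{int}M$, $|\nu|<1$ and
$$
z_{\bar\zeta}=\nu\,\overline{z_\zeta},\qquad
\nu_{\bar\zeta}=2\nu(\varphi_{\bar z}-\nu\varphi_z)\,\overline{z_\zeta}. \tag{5.3}
$$
Define
$$
\mathcal G(\Gamma)=\frac1{2\pi}\iint_{\mathbb D}\log\frac1{|\zeta|}\;z^*(K\,dS),\qquad
\rho=\rho(M,g)=\sup_\Gamma\mathcal G(\Gamma). \tag{5.4}
$$
Constant discs show that $\rho\ge0$.

Put $w=-\log|E|$, and let $A$ be the real $1$-form defined by $iA=\varphi_{\bar z}\,d\bar z-\varphi_z\,dz$. Then $dA=K\,dS$ and $iA(L)=b$. Hence $E^{-1}dE+iA$ is of type $(1,0)$.

Along a holomorphic disc this says that $\partial_{\bar\zeta}\log E=-i(z^*A)(\partial_{\bar\zeta})$. Applying $4\operatorname{Re}\partial_\zeta$, we obtain
$$-\Delta(w\circ\Gamma)\,d\zeta^1\wedge d\zeta^2=z^*(K\,dS).$$
Green's formula now gives
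$$
\mathcal G(\Gamma)=w(\Gamma(0))-\frac1{2\pi}\int_0^{2\pi}w(\Gamma(e^{it}))\,dt. \tag{5.5}
$$
In particular, $\rho\le\max w-\min w<\infty$. The plurisubharmonic function $w^*$ from (C) satisfies
$$
w^*\le w,\qquad \rho=\sup_{Z^\circ}(w-w^*). \tag{5.6}
$$

**Theorem 2.** *For every integer $k\ge1$ and every $Q\in\mathcal A$, there is $V\in C^\infty(Z^\circ)$, holomorphic in $\nu$, such that $(L+kb)V=Q$ and*
$$
\int_Z|V|^2(1-|\nu|)^2\,d\Lambda\le Ce^{2k\rho}\int_Z|Q|^2\,d\Lambda .
$$
*The constant is independent of $k$ and $Q$.*

**Proof.** Consider the $(0,1)$-form
$$\alpha=\frac{E^{-k}Q}{1-|\nu|^2}\,\bar\vartheta_1 .$$
It satisfies $\alpha(L)=E^{-k}Q$ and $\alpha(\partial_{\bar\nu})=0$. It is $\bar\partial$-closed, because $E^{-k}Q$ is holomorphic in $\nu$ and $[L,\partial_{\bar\nu}]=0$. By Lemma 5(a),
$$|\alpha|_\omega^2\le Ce^{2kw}|Q|^2(1-|\nu|)^{-2}.$$

Apply (B) to $\alpha\wedge\Omega$ with the weight $\Psi=2kw^*+\psi_0+\sigma$. Write the solution as $W\Omega$. Then $\bar\partial W=\alpha$, so $W$ is smooth. The factors $e^{-\psi_0}$ and $\Omega\wedge\bar\Omega$ each contribute one power of $1-|\nu|$. Therefore
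$$
\int|W|^2e^{-2kw^*}(1-|\nu|)^2\,d\Lambda\le C\int|Q|^2e^{2k(w-w^*)}\,d\Lambda .
$$
Put $V=E^kW$. Since $|V|=|W|e^{-kw}$, the estimate follows from (5.6). ∎

## 6. The exact growth of the stability constant

**Theorem 3.** *Let $(M,g)$ be a smooth simple surface, and let $\rho$ be given by (5.4). Then*
$$
\kappa_m\le C\sqrt{m+1}\;e^{\rho m}\quad\text{for all }m\ge0,
\qquad\text{and}\qquad
\lim_{m\to\infty}\frac{\log\kappa_m}{m}=\rho .
$$

**Proof.** Throughout the proof $k=m+2$. We write $u^{(l)}$ for the term of the Fourier series of $u$ that is proportional to $\mu^l$.

*Upper bound.* Let $f\in P_m$ and $u=\mathcal Uf$. Extend $u|_{\partial SM}$ to a smooth function $\eta$ with $\|\eta\|_{H^3}\le C\|\mathcal Df\|_{H^3}$. Then $\tilde u=u-\eta$ vanishes on $\partial SM$. For an integer $J\ge0$, put
$$
q=\sum_{j=0}^J(1+j)\,\tilde u^{(m+1+2j)},\qquad
S_J=(\tilde u,q)=\sum_{j=0}^J(1+j)\|\tilde u^{(m+1+2j)}\|^2 .
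$$

Write $q=e^{-\varphi}\mu^{k-1}Q$ with $Q\in\mathcal A$. Let $V=\sum_jV_j(z)\nu^j$ be the solution from Theorem 2, and put $v_j=V_j\mu^{k+2j}$. The integrals over $\mathbb D$ of $|\nu|^{2j}$ and $|\nu|^{2j}(1-|\nu|)^2$ are comparable to $(1+j)^{-1}$ and $(1+j)^{-3}$ respectively. Hence
$$
\sum_{j\ge0}(1+j)^{-3}\|v_j\|^2\le Ce^{2m\rho}S_J .
$$

By (5.1), the equation $X\sum_jv_j=q$ holds mode by mode in the interior. Each mode of $\tilde u$ is in $H_0^1$, so we may integrate by parts mode by mode. The resulting series converges absolutely, since $\tilde u$ is smooth. As $f$ has no modes above $m$, we get
$$
S_J=-\sum_j(X\tilde u,v_j)=\sum_j\big((X\eta)^{(k+2j)},v_j\big)
\le C\|\eta\|_{H^3}\,e^{m\rho}S_J^{1/2}.
$$
Let $J\to\infty$, and use $m+1+2j\le2(m+1)(1+j)$. This gives
$$
\sum_{l=m+1,\,m+3,\dots}l\,\|u^{(l)}\|^2\le C(m+1)e^{2m\rho}\|\mathcal Df\|_{H^3}^2. \tag{6.1}
$$

For a single mode $l\ge1$ on a surface,
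$$\|\nabla^hu^{(l)}\|^2=\|X_+u^{(l)}\|^2+\|X_-u^{(l)}\|^2 .$$
Identity (3.2) therefore becomes
$$
\|X_-u^{(l)}\|^2=\|X_+u^{(l)}\|^2+\frac l2\,(Ku^{(l)},u^{(l)})+\frac1{2l}B(u^{(l)}).
$$
For $l\ge m+1$ we have $X_+u^{(l)}=-X_-u^{(l+2)}$, so these identities telescope. Estimate (3.3) holds for the modes $u^{(l)}$ as well. Together with (6.1), it yields
$$
\|X_-u^{(m+1)}\|^2\le C(m+1)e^{2m\rho}\|\mathcal Df\|_{H^3}^2 .
$$
The same argument applied to $\bar f$ bounds $X_-u^{(-m-1)}$. Lemma 2(a) now gives the upper bound.

*Lower bound.* Fix a holomorphic disc $\Gamma$, and let $y\in\operatorname{int}M$ be the base point of its centre. The constants $C$ and $N$ below may depend on $\Gamma$. Put $q=e^{-\varphi}\mu^{k-1}Q_{y,k}$, so that $\|q\|\le Ck$.

Let $u\in C_c^\infty(\operatorname{int}SM)$ have only the modes $m+1,m+3,\dots$. Lemma 2(b) and the Sobolev embedding in dimension three give
$$
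|(u,q)|\le Ck\kappa_m\|(Xu)_{>m}\|_{H^{s+2}} .
$$
By the Hahn–Banach theorem, there is a distribution $v$ such that
$$
\|v\|_{H^{-s-2}}\le Ck\kappa_m,\qquad ((Xu)_{>m},v)=-(u,q)\quad\text{for all such }u .
$$
Replace $v$ by its projection onto the modes $k,k+2,\dots$. This preserves both properties, since Fourier projections are uniformly bounded in Sobolev spaces. Now $Xv$ and $q$ have only the modes $m+1,m+3,\dots$, and it follows that $Xv=q$.

Write $v=\sum_jV_j(z)\mu^{k+2j}$. Then
$$\|V_j\|_{H^{-s-2}}\le Ck\kappa_m(k+2j)^{s+2}.$$
Thus $V=\sum_jV_j\nu^j$ is a distribution on $Z^\circ$, and its $H^{-s-2}$ norm on any fixed relatively compact set is at most $Ck^N\kappa_m$. It solves the elliptic system
$$
\partial_{\bar\nu}V=0,\qquad LV=Q_{y,k}-kbV,
$$
so it is smooth.

Apply the interior estimate for the fixed elliptic system $(L,\partial_{\bar\nu})$ finitely many times. Each application gains one derivative and costs a factor $Ck$. The derivatives of $Q_{y,k}$ grow polynomially in $k$. After increasing $N$, we obtain
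$$\sup_{\Gamma(\overline{\mathbb D})}|V|\le Ck^N\kappa_m .$$

Define $F$ by (5.2). Then $|F(\Gamma(0))|=1$, and $|F|\le Ck^N\kappa_m$ on the disc. The function $E^{-k}F$ is holomorphic on $Z^\circ$, so $\log|F|+kw$ is subharmonic along $\Gamma$. The mean value inequality and (5.5) give
$$
k\,\mathcal G(\Gamma)\le\log\kappa_m+N\log k+C .
$$
Divide by $m$, let $m\to\infty$, and take the supremum over $\Gamma$. This gives $\liminf m^{-1}\log\kappa_m\ge\rho$ and completes the proof. ∎

**Corollary 1.** *On a simple surface, $\kappa_m$ is bounded if $K\le0$, and grows exponentially otherwise. For every simply connected domain $D\Subset\operatorname{int}M$ and every $x\in D$,*
$$
\rho\ge\iint_D\mathsf G_D(x,\cdot)\,K\,dS,
$$
*where $\mathsf G_D$ is the positive Dirichlet Green function of $D$.*

**Proof.** The system (5.3) is solved by $\nu=0$ and any holomorphic $z(\zeta)$. Take dilates of a Riemann map onto $D$ sending $0$ to $x$. In the limit they give the inequality. If $K$ is positive somewhere, choose $D$ inside $\{K>0\}$ to get $\rho>0$. The bounded case is Theorem 1(a). ∎

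**Example 1.** For the Euclidean disc, $E=1$ and $\rho=0$. Some of the singular values in [8] contain the factor $2^{-m/2}$. This factor comes from the pointwise tensor norm used there, which weights the Fourier modes by binomial coefficients. In the norm of $L^2(SM)$, Theorem 1(a) gives bounded $\kappa_m$.

**Example 2.** Let $M$ be a cap of radius $r<\pi/2$ on the unit sphere:
$$g=\frac{4|dz|^2}{(1+|z|^2)^2},\qquad |z|\le\tan\frac r2 .$$
Here $b=(\nu\bar z-z)/(1+|z|^2)$. Differentiation shows that the functions
$$
F_1=\frac{1+\nu\bar z^2}{1+|z|^2},\qquad F_2=\frac{z-\nu\bar z}{1+|z|^2}
$$
satisfy $(L-b)F_j=0$. We may take $E=1/F_1$. Then $w=\log|F_1|$ lies between $\log\cos r$ and $0$, so $\rho\le-\log\cos r$.

For the opposite inequality, consider the holomorphic function $E^2(F_2^2+\nu\sin^2r)$. Put $t=|z|^2$. This function vanishes on the graph $\nu=-z^2S(t)$, where $S(t)$ is the smaller root of
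$$(1+tS)^2=S(1+t)^2\sin^2r .$$
The root is smooth on $0\le t<\tan^2(r/2)$. It satisfies $0\le tS<1$, and $tS\to1$ at the right endpoint. The graph is therefore a complex curve in $Z^\circ$ through $(0,0)$.

On this curve,
$$w=\log\frac{1-t^2S}{1+t},$$
which tends to $\log\cos r$ at the boundary. The maximum principle gives $w^*(0,0)\le\log\cos r$, whereas $w(0,0)=0$. By (5.6) and Theorem 3,
$$
\rho=-\log\cos r,\qquad \lim_{m\to\infty}\kappa_m^{1/m}=\frac1{\cos r}.
$$
For a cap of radius $\pi/3$ we get $\kappa_m=2^{m+o(m)}$. The rate tends to infinity as the cap approaches a hemisphere.

## 7. Conclusion

Tensor tomography on a simple manifold is stable uniformly in the rank exactly when the curvature is nonpositive. On a simple surface, any positive curvature produces exponential growth of the stability constant, with the exponent (5.4).

Two points are not settled here. In dimensions $n\ge3$ with some positive curvature we prove only lower bounds for $\kappa_m$, and we do not know whether its growth is always at most exponential. Also, the restriction $s\ge3$ comes from the proof, and we have not determined the rate for the sharp data norm $H^{1/2}$.
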